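\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\wM}{\widehat M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}

\title{Anosov diffeomorphisms of aspherical Thurston geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
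We prove that a closed aspherical manifold of any dimension that carries a Thurston geometry supports an Anosov diffeomorphism only if it is homeomorphic to an infranilmanifold. We also exclude Anosov diffeomorphisms from every product with a hyperbolic surface, which answers a question of Gogolev and Lafont. Transitivity is not assumed.
\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed manifold $M$ is called {\em Anosov} if there is a $Df$-invariant splitting $TM=E^u\oplus E^s$ such that $E^u$ is uniformly expanded and $E^s$ is uniformly contracted. The basic examples are the hyperbolic affine automorphisms of infranilmanifolds.

The Anosov--Smale conjecture predicts that only manifolds homeomorphic to infranilmanifolds support Anosov diffeomorphisms; see~\cite{Smale,Franks}. It holds when one of the two bundles is a line bundle~\cite{Franks,Newhouse}, and so in dimensions at most three. Hirsch~\cite{Hirsch} obtained obstructions for polycyclic fundamental groups, and Yano~\cite{Yano} showed that negatively curved manifolds have no transitive Anosov diffeomorphisms. Gogolev and Lafont~\cite{GL} removed the transitivity assumption from Yano's result in dimensions at least three.

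Thurston's geometries form a natural class on which to test the conjecture. Neofytidis~\cite{Neo4} ruled out transitive Anosov diffeomorphisms on the geometric $4$-manifolds that are not covered by a product of two surfaces of positive genus; see also the survey~\cite{NeoSurvey}. We call a manifold {\em geometric} if it has a locally homogeneous Riemannian metric. Our aim is to prove the conjecture for all aspherical geometric manifolds:

\begin{thm}\label{t:main}
Let $M$ be a closed aspherical geometric manifold. If $M$ supports an Anosov diffeomorphism, then $M$ is homeomorphic to an infranilmanifold.
\end{thm}

We do not treat the non-aspherical geometries in general. These include $S^3\times S^3$, to which our obstructions do not apply; cf.~\cite{GRH}.

The hardest geometries are those with a factor $\HH^2$, because surface groups have many outer automorphisms. Gogolev and Lafont~\cite{GL} excluded Anosov diffeomorphisms from products $B\times N$, where $N$ is an infranilmanifold and $B$ belongs to a class of aspherical manifolds with finite $\Out(\pi_1(B))$. They asked whether a product of two closed aspherical surfaces, at least one of them hyperbolic, can support an Anosov diffeomorphism. Further products were treated in~\cite{NeoI,NeoII}, and Zhang~\cite{Zhang} gave a partial answer for surfaces under additional hypotheses, including transitivity. We answer the question in the negative, and we allow the second factor to be arbitrary:

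\begin{thm}\label{t:products}
Let $B$ be a closed aspherical manifold of dimension at least two which either has word hyperbolic fundamental group or is locally symmetric of non-compact type. Then $B\times N$ supports no Anosov diffeomorphism, for any closed manifold $N$.
\end{thm}

As an application, we complete the picture in dimension four:

\begin{cor}\label{c:four}
A closed $4$-manifold that carries a Thurston geometry and supports an Anosov diffeomorphism is flat.
\end{cor}

Our starting point is the factorization argument by which Neofytidis~\cite{NeoOrder} ordered the four-dimensional geometries. One passes to a finite cover that fibers over a smaller aspherical manifold, observes that certain normal subgroups cannot survive in the fundamental group of that manifold, and concludes that a given map descends to the base. Related reductions for Anosov diffeomorphisms appear in~\cite{GL,Neo4}. We apply this argument in every dimension. It leaves two cases, which need new obstructions: either the diffeomorphism covers the identity of the base, or the base is a hyperbolic surface and the monodromy is homologically trivial. In the second case we use currents in the spirit of Ruelle and Sullivan~\cite{RS} to show that transversality of $E^u$ and $E^s$ is incompatible with a singularity of the map on the base.

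\subsection*{Outline}
Section \ref{s:growth} relates periodic points to the growth of differential forms. In Section \ref{s:geom} we carry out the factorization argument for the aspherical geometries. The two resulting cases are excluded in Sections \ref{s:identity} and \ref{s:surface}, and in Section \ref{s:end} we deduce the statements above.

\section{Periodic points and growth of forms}\label{s:growth}

Manifolds are smooth and connected, and cohomology has real coefficients. Covering spaces carry lifted metrics. We write $a_n\lesssim b_n$ if $a_n\leq P(n)b_n$ for some polynomial $P$.

\subsection{Standard facts}
Let $f\colon M\longrightarrow M$ be Anosov, and let $u,s\geq1$ be the ranks of $E^u,E^s$. The Anosov condition is $C^1$-open, so we may assume that $f$ is $C^\infty$. We call $f$ {\em oriented} if $E^u$ and $E^s$ are oriented and $Df$ preserves both orientations. Some power of $f$ lifts to any given finite cover of $M$. Thus we obtain an oriented Anosov diffeomorphism after passing to a finite cover and a power, and we may pass to further finite covers and powers afterwards.

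From now on $f$ is oriented. Every fixed point of $f^k$ has index $(-1)^u$, so
\begin{equation}\label{eq:lef}
\#\Fix(f^k)=|L(f^k)|,
\end{equation}
where $L$ denotes the Lefschetz number.

Let $J_n$ be the Jacobian of $Df^n$ along $E^u$. Let $\omega^u$ be the continuous $u$-form with kernel $E^s$ that restricts to the volume form of $E^u$. Define $\omega^s$ symmetrically, and orient $M$ by $\omega^u\wedge\omega^s$. Decomposing exterior powers according to $E^u\oplus E^s$, we find $C>0$ and $0<\theta<1$ such that every $j$-form $\alpha$ satisfies
\begin{equation}\label{eq:point}
\begin{aligned}
|f^{n*}\alpha|&\leq C\theta^nJ_n\cdot|\alpha|\circ f^n&&\text{if } j\neq u,\\
|f^{n*}\alpha-J_n\cdot(\alpha^u\circ f^n)\,\omega^u|&\leq C\theta^nJ_n\cdot|\alpha|\circ f^n&&\text{if } j=u.
\end{aligned}
\end{equation}
Here $\alpha^u$ is the function for which $\alpha=\alpha^u\omega^u$ on $E^u$. We choose $C$ and $\theta$ to work for $f^{-1}$ as well.

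Fix a small $\varepsilon>0$. A set $X\subset M$ is called {\em $n$-small} if $f^j(X)$ has diameter at most $2\varepsilon$ for $0\leq j\leq n$. We use the following two results; see~\cite{Bowen,KH}.
\begin{itemize}
\item {\em Volume lemma, with bounded distortion.} The integrals $\int_XJ_n$ are bounded, uniformly in $n$ and in the closed $n$-small set $X$.
\item {\em Closing lemma.} There is $0<\varepsilon'\leq\varepsilon$ such that, if $d(x,f^kx)<\varepsilon'$, then some $z\in\Fix(f^k)$ satisfies $d(f^jx,f^jz)<\varepsilon$ for $0\leq j\leq k$.
\end{itemize}
Since $\varepsilon$ is small, the closing lemma also holds for every lift of $f$ to a covering of $M$.

\subsection{Orbits that stay in a compact set}

\begin{lem}\label{l:growth}
Let $F$ be a lift of $f$ to a covering $W$ of $M$, let $Q\subset W$ be compact and let $\rho\geq1$. Suppose that $F^k$ has $O(\rho^k)$ fixed points in the $\varepsilon$-neighborhood of $Q$. Then the image in $M$ of
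\[
Q_n=\{x\ |\ F^jx\in Q\text{ for }0\leq j\leq n\}
\]
is covered by $\lesssim\rho^n$ sets that are $n$-small. In particular, $\int_{Q_n}J_n\lesssim\rho^n$.
\end{lem}
\begin{proof}
Partition $Q$ into $m$ sets of diameter less than $\varepsilon'$. We cut the orbit segment of $x\in Q_n$ into {\em blocks}. The first block runs from $x$ to the last visit of the segment to the partition element containing $x$. The second block starts one step later and is defined in the same way, and so on. There are at most $m$ blocks.

A block with $k\geq1$ steps is $\varepsilon$-shadowed by a fixed point of $F^k$. Record the lengths of the blocks, these fixed points, and the partition element of each block with no steps. There are $O((n+1)^m\rho^n)$ possible records, and the points with a given record project to an $n$-small set. The last claim follows from the volume lemma, because $Q\longrightarrow M$ has bounded multiplicity.
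\end{proof}

The following consequence goes back in essence to~\cite{SW,RS}.

\begin{prop}\label{p:gap}
The spectral radius $\rho$ of $f^*$ on $H^*(M)$ is attained only in degree $u$.
\end{prop}
\begin{proof}
By (\ref{eq:lef}), Lemma \ref{l:growth} applies with $Q=M$. Hence (\ref{eq:point}) gives $\|f^{n*}\alpha\|_{L^1}\lesssim\theta^n\rho^n$ for every closed form $\alpha$ of degree $j\neq u$. By Poincar\'e duality, the spectral radius on $H^j(M)$ is at most $\theta\rho$.
\end{proof}

\section{The aspherical geometries}\label{s:geom}

In this section we show that self-maps of geometric manifolds descend to a suitable base. Bundles are smooth and have connected fibers.

\subsection{Factorization through a direct factor}

\begin{lem}\label{l:factor}
Let $B$ be a closed oriented aspherical manifold of positive dimension. Suppose that $\Delta=\pi_1(B)$ is Hopfian and does not contain two non-trivial normal subgroups that commute. Let $N$ be a closed manifold and $h$ a self-homotopy equivalence of $B\times N$. Then some positive power of $h_*$ preserves $\pi_1(N)$ and induces an automorphism of $\Delta$.
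\end{lem}
\begin{proof}
Let $p$ be the projection to $B$, let $\iota\colon B\longrightarrow B\times N$ be a slice, and put $p_k=p\circ h^k$. The images of $\Delta$ and $\pi_1(N)$ under $p_{k*}$ are normal and commute, so one of them is trivial.

Suppose that $\Delta$ is killed for every $k\geq1$. Then $p_k\circ h^{-l}\circ\iota$ is null-homotopic for $k>l$ and homotopic to the identity for $k=l$. Thus the pullbacks of the top class of $B$ under the maps $p_k$ are linearly independent, which is impossible. Hence some $p_{k*}$ kills $\pi_1(N)$. It induces a surjective endomorphism of $\Delta$, and so an automorphism.
\end{proof}

The hypotheses on $\Delta$ hold for torsion-free non-elementary hyperbolic groups, which are Hopfian by~\cite{Sela}. They also hold for irreducible lattices in connected center-free semisimple Lie groups without compact factors. Such lattices are residually finite, and their non-trivial normal subgroups are Zariski dense.

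\subsection{Factorization through a locally symmetric base}

We recall some facts about a lattice $\Gamma$ in a connected Lie group $G$. Let $G_{\rm am}$ be the largest closed amenable normal subgroup of $G$, and let $G_{\rm nil}$ be the nilradical. The group $S=G/G_{\rm am}$ is semisimple and center-free, without compact factors.
\begin{itemize}
\item[(a)] The image of $\Gamma$ in $S$ is a lattice; see~\cite[Theorem 1.3]{Geng} and~\cite[Ch. V]{Raghunathan}.
\item[(b)] If $G$ has no non-trivial compact connected normal subgroup, then $\Gamma\cap G_{\rm nil}$ is a lattice in $G_{\rm nil}$; this is due to Mostow, see~\cite[Theorem 1.3]{Geng}.
\item[(c)] Discrete subgroups of connected amenable Lie groups are virtually polycyclic~\cite{Milnor}. Since the component group of $G_{\rm am}$ is finitely generated and Abelian, $\Gamma\cap G_{\rm am}$ is virtually polycyclic.
\end{itemize}

\begin{prop}\label{p:structure}
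Let $f$ be a diffeomorphism of a closed aspherical geometric manifold $M$. After passing to a finite cover and a power, one of the following holds:
\begin{itemize}
\item[(1)] $\pi_1(M)$ is virtually polycyclic;
\item[(2)] there is a bundle $p\colon M\longrightarrow B$ over a closed oriented aspherical manifold of positive dimension with $p\circ f\simeq p$;
\item[(3)] there is a bundle $p\colon M\longrightarrow\Sigma$ over a closed oriented hyperbolic surface, whose monodromy acts trivially on the cohomology of the fiber, with $p\circ f\simeq\varphi\circ p$ for a homeomorphism $\varphi$ of $\Sigma$.
\end{itemize}
\end{prop}
\begin{proof}
The universal cover of $M$ is $X=G/K$, where $G$ is the identity component of its isometry group and $K$ is compact. After passing to a finite cover, $\Gamma=\pi_1(M)$ is a cocompact lattice in $G$. Since $X$ is contractible, $K$ is a maximal compact subgroup. A compact normal subgroup of $G$ therefore lies in $K$, acts trivially on $X$, and is trivial. In particular, (b) applies and $G_{\rm nil}$ is simply connected.

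If $S$ is trivial, then (1) holds by (c). Otherwise we may assume that the image of $\Gamma$ in $S$ is a product of torsion-free irreducible lattices. Let $\Delta\subset S_1$ be one of them and let $q\colon G\longrightarrow S_1$ be the projection. It induces an equivariant submersion from $X$ to the symmetric space of $S_1$. This descends to a bundle $p\colon M\longrightarrow B$ with $\pi_1(B)=\Delta$.

By Borel density and the Tits alternative, the image of $\Gamma$ in $S$ has no non-trivial amenable normal subgroup. So $\Gamma\cap G_{\rm am}$ is the largest amenable normal subgroup of $\Gamma$, and $f_*$ descends to the quotient. By Lemma \ref{l:factor}, a power of $f_*$ descends further to an automorphism of $\Delta$. If this automorphism has finite order in $\Out(\Delta)$, then (2) holds. By Mostow rigidity~\cite{Mostow}, this is the case unless $S_1=PSL_2(\R)$.

Suppose then that $S_1=PSL_2(\R)$. Let $\mathfrak g$ be the Lie algebra of $G$, with radical $\fr$ and nilradical $\fn$. Let $\fl$ be the simple ideal of a Levi subalgebra that maps onto the Lie algebra of $S_1$.

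\medskip
\noindent{\em The case $[\fl,\fr]=0$.} The connected subgroup $L$ with Lie algebra $\fl$ commutes with $\ker q$. Hence it acts isometrically on $\wM=(\Gamma\cap\ker q)\backslash X$, and it permutes transitively the fibers of $\wM\longrightarrow\HH^2$. Fix a fiber $Y$. For $\gamma\in\Delta$, choose $l\in L$ such that $l^{-1}\gamma$ preserves $Y$. Since $L$ is connected, $\gamma$ acts on $H^*(\wM)=H^*(Y)$ as the isometry $l^{-1}\gamma$ of $Y$ does. The isometry group of $Y$ is compact, so it acts on $H^*(Y)$ through a finite group. After passing to a finite cover of $B$, we obtain (3).

\medskip
\noindent{\em The case $[\fl,\fr]\neq0$.} We have $[\fl,\fr]\subset\fn$, so $[\fl,\fn]\neq0$ by complete reducibility. The Fitting subgroup of $\Gamma\cap G_{\rm am}$ is finitely generated, torsion-free, nilpotent and characteristic in $\Gamma$, and it contains $\Gamma\cap G_{\rm nil}$. Let $\mathfrak m$ be its complex Mal'cev Lie algebra. By (b), $\fn_\C$ is a $\Gamma$-submodule of $\mathfrak m$. Let $\mathbf H$ be the Zariski closure of the image of $\Gamma$ in $GL(\mathfrak m)$. The automorphism $f_*$ acts linearly on $\mathfrak m$ and normalizes $\mathbf H$.

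Let $\mathfrak g_1\subset\mathfrak{gl}(\fn_\C)$ be the image of $\mathfrak g_\C$. Then $\fl_\C$ is a simple ideal of $\mathfrak g_1/\mathrm{rad}(\mathfrak g_1)$. The elements of $GL(\fn_\C)$ that normalize $\mathfrak g_1$ and preserve this ideal form an algebraic group containing the image of $G$, and $G$ acts on the ideal through $q$. Thus $p_*\colon\Gamma\longrightarrow\Delta$ factors through an algebraic homomorphism
\[
\mathbf H\longrightarrow\mathrm{Aut}(\fl_\C)=PGL_2(\C),
\]
which is onto because $\Delta$ is Zariski dense. Up to conjugacy there are only finitely many such surjections, since each is determined by a simple quotient of the Lie algebra of $\mathbf H$. Hence $p_*\circ f_*^k$ is conjugate to $p_*$ in $PGL_2(\C)$ for some $k\geq1$. As $\Delta$ has finite index in its normalizer in $PGL_2(\C)$, we obtain (2).
\end{proof}

\section{Diffeomorphisms that cover the identity}\label{s:identity}

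We first deal with case (1) of Proposition \ref{p:structure}. The argument is Hirsch's, and we include it for completeness.

\begin{prop}[\cite{Hirsch}]\label{p:polycyclic}
If a closed aspherical manifold $M$ with virtually polycyclic fundamental group $\Gamma$ supports an Anosov diffeomorphism $f$, then $\Gamma$ is virtually nilpotent.
\end{prop}
\begin{proof}
We may assume that $f$ is oriented. By Mal'cev's theorem, $\Gamma\rtimes_{f_*}\Z$ has a finite index subgroup $P$ such that $[P,P]$ is nilpotent. Put $\Gamma_0=\Gamma\cap P$. If $\Gamma$ is not virtually nilpotent, then $\Gamma_0/[P,P]$ is infinite. So there is a surjection $\Gamma_0\longrightarrow\Z$ that is invariant under conjugation by $P$.

It follows that some lift $h$ of a positive power of $f$ to the cover with group $\Gamma_0$ lifts further to an infinite cyclic cover, where it commutes with the deck group. That cover is aspherical with virtually polycyclic fundamental group, so its cohomology is finite-dimensional. The Wang sequence gives $L(h^k)=0$ for all $k\geq1$. By (\ref{eq:lef}), $h$ has no periodic points, which contradicts the closing lemma.
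\end{proof}

Next we exclude case (2). There is no assumption on the fiber or on the monodromy.

\begin{thm}\label{t:identity}
Let $p\colon M\longrightarrow B$ be a bundle with closed fiber $Y$ over a closed oriented aspherical manifold of dimension $b>0$. Then no oriented Anosov diffeomorphism $f$ of $M$ satisfies $p\circ f\simeq p$.
\end{thm}
\begin{proof}
Suppose that $f$ is such a diffeomorphism. It is homotopic to a map $f_1$ with $p\circ f_1=p$. Let $\Delta=\pi_1(B)$ and let $\wM\cong\widetilde B\times Y$ be the corresponding cover of $M$. Let $F_1$ be the lift of $f_1$ that covers the identity of $\widetilde B$, and let $F$ be the lift of $f$ obtained by lifting the homotopy. Both commute with $\Delta$.

We claim that $d(x,F^nx)$ is bounded, uniformly in $x$ and $n$. All fixed points of $f^k$ have the same index, so every non-empty fixed point class is essential and survives a homotopy~\cite{Jiang}. Thus, if $\gamma F^k$ has a fixed point for some $\gamma\in\Delta$, then so does $\gamma F_1^k$, and this forces $\gamma=1$. In other words, periodic orbits of $f$ lift to periodic orbits of $F$. Now cut an orbit segment of $f$ into at most $m$ blocks, as in the proof of Lemma \ref{l:growth} with $Q=M$. By the closing lemma, the endpoints of each lifted block are at distance at most $2\varepsilon$. Each step between two blocks moves points by a bounded amount. This proves the claim.

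Let $A$ be the action of $F$ on $H^*(\wM)=H^*(Y)$, and let $\rho\geq1$ be its spectral radius. By the Serre spectral sequence, every eigenvalue of $f^*$ on $H^*(M)$ is an eigenvalue of $A$. So $\#\Fix(f^k)=O(\rho^k)$. The claim, Lemma \ref{l:growth} and (\ref{eq:point}) now give
\begin{equation}\label{eq:bounded}
\|F^{n*}\alpha\|_{L^1(Q)}\lesssim\theta^n\rho^n
\end{equation}
for every compact $Q\subset\wM$ and every form $\alpha$ of degree different from $u$.

Let $\eta$ be a closed complex $j$-form on $\wM$ that represents an eigenvector of $A$, with eigenvalue $\mu$ of modulus $\rho$. Let $\beta$ be the pullback of a compactly supported $b$-form on $\widetilde B$ with integral one. Choose a closed form $\eta'$ with $\int\beta\wedge\eta\wedge\eta'=1$. Since $F$ is properly homotopic to $F_1$, it fixes the class of $\beta$ in $H^b_c(\wM)$. Hence
\[
\mu^n=\int\beta\wedge F^{n*}\eta\wedge\eta'=\int F^{n*}(\beta\wedge\eta)\wedge\eta'.
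\]
By the claim, both integrands are supported in a compact set independent of $n$. By (\ref{eq:bounded}), the first equality forces $j=u$ and the second forces $j+b=u$. This is impossible.
\end{proof}

\section{Bundles over hyperbolic surfaces}\label{s:surface}

In this section we exclude case (3) of Proposition \ref{p:structure}:

\begin{thm}\label{t:surface}
Let $p\colon M\longrightarrow\Sigma$ be a bundle with closed fiber $Y$ over a closed oriented hyperbolic surface, whose monodromy acts trivially on $H^*(Y)$. Then no oriented Anosov diffeomorphism $f$ of $M$ satisfies $p\circ f\simeq\varphi\circ p$ for a homeomorphism $\varphi$ of $\Sigma$.
\end{thm}

Suppose that $f$ and $\varphi$ exist. We may assume that $\varphi$ preserves orientation. Let $\Delta=\pi_1(\Sigma)$ and let $\wM\cong\HH^2\times Y$ be the corresponding cover of $M$. We denote all bundle projections by $p$. Lifts $F$ of $f^k$ to $\wM$ correspond bijectively to lifts $\Phi$ of $\varphi^k$ to $\HH^2$, by the condition that $p\circ F$ is at bounded distance from $\Phi\circ p$. We use the same terminology for corresponding lifts.

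Since $\Delta$ acts trivially on $V=H^*(\wM)=H^*(Y)$, all lifts of $f$ induce the same automorphism $A$ of $V$. Let $\rho\geq1$ be its spectral radius. By Poincar\'e duality on $Y$, this is also the spectral radius of $A^{-1}$. Let $V_+$ and $V_-$ be the sums of the generalized eigenspaces for the eigenvalues of modulus $\rho$ and $\rho^{-1}$ respectively. These graded spaces are dual under the cup product, and $|A^{-n}\eta|\lesssim\rho^{-n}|\eta|$ for $\eta\in V_+$.

\subsection{Dynamics at infinity}

Let $\Lambda\subset\Delta$ be a finitely generated subgroup of infinite index. Then $\Sigma_\Lambda=\Lambda\backslash\HH^2$ is the interior of a compact surface. The boundary $\partial$ of this surface is the quotient of the domain of discontinuity of $\Lambda$ in $\partial\HH^2$. We compactify $M_\Lambda=\Lambda\backslash\wM$ by the same circles, declaring that $x\to\xi\in\partial$ if $p(x)\to\xi$. Corresponding lifts $F,\Phi$ that normalize $\Lambda$ act on these compactifications, and they agree on $\partial$.

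\begin{defn}
Let $\Phi$ be a lift of a positive power of $\varphi$ that normalizes $\Lambda$. The pair $(\Lambda,\Phi)$ is {\em simple} if the following hold:
\begin{itemize}
\item $\Phi$ has finitely many fixed points on each circle of $\partial$; they are alternately attracting and repelling, with at least two of each kind;
\item all eigenvalues of $\Phi$ on $H_1(\Sigma_\Lambda)$ have modulus one.
\end{itemize}
The {\em basin} of a fixed point is the open arc around it between the two adjacent fixed points. We call $\Phi$ a {\em saddle} if $(1,\Phi)$ is simple with exactly two attracting points.
\end{defn}

The following is a consequence of Nielsen--Thurston theory.

\begin{prop}\label{p:NT}
After replacing $\varphi$ by a power, one of the following holds:
\begin{itemize}
\item[(1)] $\varphi$ is isotopic to a (possibly empty) product of Dehn twists about disjoint curves.
\item[(2)] There is a simple pair $(\Lambda,\Phi)$ with at least three attracting points on each circle of $\partial$. Moreover, for each attracting point $a$ with basin $I$, there is a saddle whose two repelling points lie in one lift of $I$, on opposite sides of the lift of $a$. The same is true with ``attracting'' and ``repelling'' exchanged.
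\end{itemize}
\end{prop}
\begin{proof}
Put $\varphi$ in Thurston normal form and assume that it has a pseudo-Anosov piece, since otherwise (1) holds. We regard the boundary curves of such a piece as punctures. After taking a power, $\varphi$ fixes all pieces, singularities, punctures and prongs.

We recall the following about the universal cover of a pseudo-Anosov piece; see~\cite{CB,HT}. Rays in the two invariant foliations that do not run into a puncture have endpoints at infinity. These endpoints are not cusps, and two of them agree only if the rays eventually coincide. A lift that fixes a point or a puncture, together with its prongs, fixes at infinity exactly the endpoints of these prongs and the puncture, if any. The endpoints of the expanded prongs are attracting and those of the contracted prongs are repelling. The circle at infinity of the piece is obtained from $\partial\HH^2$ by collapsing the arcs behind its boundary geodesics. So all these statements can be read in $\partial\HH^2$.

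If $\varphi$ is pseudo-Anosov on $\Sigma$, take $\Lambda=1$ and let $\Phi$ fix a singular point and its prongs, of which there are at least three of each kind.

Otherwise, let $C$ be a component of the closure of the complement of the pseudo-Anosov pieces; it may be an annulus. On $C$, the map $\varphi$ is isotopic to a product of disjoint twists. Let $\Phi$ preserve a lift of $C$, with stabilizer $\Lambda_0\cong\pi_1(C)$. Each ideal boundary circle of $\Sigma_{\Lambda_0}$ lies behind a boundary curve of $C$, which is a puncture of a pseudo-Anosov piece. The fixed points on that circle are the endpoints of the prongs at the puncture. By residual finiteness, $\Lambda_0$ has a characteristic finite index subgroup $\Lambda$ that contains neither $c$ nor $c^2$, for any boundary class $c$. A power of $\Phi$ then has at least three attracting points on each ideal boundary circle of $\Sigma_\Lambda$, and it acts unipotently on $H_1(\Sigma_\Lambda)$.

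Finally, consider the expanded prong that ends at a lift of $a$. Choose a lift $t$ of a regular periodic point, close to an interior point of this prong. The contracted leaf through $t$ has no singularities. It crosses the prong once and misses the two neighboring contracted prongs. Hence its endpoints lie in the lift of $I$, on opposite sides of the lift of $a$. A lift of a power of $\varphi$ that fixes $t$ and its four prongs is the required saddle. The last assertion is symmetric.
\end{proof}

Case (1) can be excluded at once. Here $\varphi^*$ is unipotent, and $f$ acts by $\varphi^*\otimes A$ on the term $E_2=H^*(\Sigma)\otimes V$ of the Serre spectral sequence. Let $j_0$ and $j_1$ be the lowest and the highest degree of $V_+$. The differential $d_2$ commutes with $f$, so $H^0(\Sigma)\otimes V_+^{j_0}$ and $H^2(\Sigma)\otimes V_+^{j_1}$ survive. Thus the spectral radius on $H^*(M)$ equals $\rho$ and is attained in the two degrees $j_0$ and $j_1+2$. This contradicts Proposition \ref{p:gap}. We therefore assume (2).

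In the next lemma and until the end of Section \ref{ss:positivity}, $(\Lambda,\Phi)$ is any simple pair for which $\Phi$ is a lift of $\varphi$ itself, and $F$ is the corresponding lift of $f$. The proof of the first part follows a classical argument of Nielsen.

\begin{lem}\label{l:attract}
The attracting (repelling) points of $\partial$ are attracting (repelling) for $F$ in the compactification of $M_\Lambda$. Moreover, $F^k$ has $O(\rho^k)$ fixed points in $M_\Lambda$.
\end{lem}
\begin{proof}
Let $a\in\partial\HH^2$ be a lift of an attracting point. After composing $\Phi$ with an element of $\Lambda$, we may assume that it fixes $a$. Then $\Phi$ has at least three fixed points in $\partial\HH^2$, and $a$ is isolated among them. Let $c$ be a geodesic ray to $a$.

We claim that $d(c(t),\Phi c(t))\to\infty$. Otherwise there are $\gamma_i\in\Delta$ converging to $a$ such that the lifts $\gamma_i^{-1}\Phi\gamma_i$ move a base point by a bounded amount. Along a subsequence these lifts coincide. The elements $\gamma_i\gamma_1^{-1}$ then commute with $\Phi$, so they preserve its fixed set in $\partial\HH^2$. A subsequence of them converges to $a$ on the complement of one point of $\partial\HH^2$. Applying it to two fixed points in that complement, we contradict the fact that $a$ is isolated.

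For $z\neq a$ in the closed disk, let $h(z)$ be the parameter of the projection of $z$ to $c$, and put $\tau(t)=h(\Phi c(t))$. Quasi-isometries coarsely preserve geodesics and centers of triangles. Hence $d(\Phi c(t),c(\tau(t)))$ is bounded and $h(\Phi z)=\tau(h(z))+O(1)$. By the claim and continuity, $\tau(t)-t$ tends to $+\infty$ or to $-\infty$. The sign is positive, because $a$ is attracting in the circle. Thus $h(pFx)-h(px)\to+\infty$ as $x\to a$, and $a$ is attracting for $F$. The same holds for $\Phi$, and repelling points are treated symmetrically.

This also shows that, for each $k\geq1$, the displacement $d(y,\Phi^ky)$ tends to infinity as $y$ tends to a fixed point in $\partial$. At the other points of $\partial$ this is clear. Hence the fixed points of $F^k$ stay in a compact set under homotopies that move points by a bounded amount.

Use such a homotopy to make $F^k$ fiber-preserving, over a compactly supported perturbation of $\Phi^k$ with finitely many fixed points. The product formula for the index~\cite[Ch. IV]{Jiang} gives
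\[
\#\Fix(F^k)=\Big|\mathrm{ind}(\Phi^k,\Sigma_\Lambda)\cdot\sum_j(-1)^j\mathrm{tr}(A^k|V^j)\Big|.
\]
On the compactified surface, attracting boundary points have index one and repelling ones have index zero. So $\mathrm{ind}(\Phi^k,\Sigma_\Lambda)$ is $L(\Phi^k)$ minus the number of attracting points. This is bounded in $k$, by the assumption on $H_1(\Sigma_\Lambda)$.
\end{proof}

Choose pairwise disjoint closed arcs in $\partial$, one containing each fixed point. Let $\cR$ be the union of the arcs containing the repelling points, and $\cA$ the union of the others. For a saddle we always let these arcs be single points. Otherwise they are neighborhoods of the fixed points.

A closed subset of $M_\Lambda$ is called an {\em s-set} if it accumulates on $\partial$ only in $\cR$, and a {\em u-set} if it accumulates only in $\cA$. The intersection of an s-set and a u-set is compact.

\begin{lem}\label{l:trap}
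If $Z$ is an s-set, then so is the closure $Z^\infty$ of $\bigcup_{n\geq0}F^{-n}Z$. If moreover $Q$ is compact, then all orbit segments from $Q$ to $Z$ lie in one compact set $Q'$. For forms $\alpha$ supported in $Z$ we have, uniformly in $\alpha$,
\begin{equation}\label{eq:estimate}
\|F^{n*}\alpha\|_{L^1(Q)}\lesssim
\begin{cases}
\rho^n\sup_{Q'}|\alpha|&\text{if }\deg\alpha=u,\\
\theta^n\rho^n\sup_{Q'}|\alpha|&\text{if }\deg\alpha\neq u.
\end{cases}
\end{equation}
\end{lem}
\begin{proof}
The forward orbit of $\xi\in\partial\setminus\cR$ avoids $\cR$ and converges to an attracting point. By Lemma \ref{l:attract}, that point has a forward invariant neighborhood disjoint from $Z$. Hence a neighborhood of $\xi$ misses every $F^{-n}Z$, and $Z^\infty$ is an s-set. Symmetrically, the closure of $\bigcup_{n\geq0}F^nQ$ is a u-set. Let $Q'$ be its intersection with $Z^\infty$. The estimate follows from (\ref{eq:point}) and Lemmas \ref{l:growth} and \ref{l:attract}.
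\end{proof}

\subsection{Currents associated with half-planes}\label{ss:currents}

The surface $\Sigma_\Lambda$ is homotopy equivalent to a graph and the monodromy is trivial on $V$. So we can choose, linearly in $\eta\in V$, closed forms $\omega(\eta)$ on $M_\Lambda$ that restrict to the class $\eta$ on each fiber.

Let $D\subset\Sigma_\Lambda$ be an embedded half-plane with geodesic boundary. We call $D$ {\em admissible} if its ideal arc has endpoints in $\cR$ and contains exactly one attracting point. Let $\chi$ be a smooth function supported in the interior of $D$ and equal to one at the points of $D$ at distance at least one from its boundary. We pull $\chi$ back to $M_\Lambda$ and put
\[
\alpha_D(\eta)=d\chi\wedge\omega(\eta).
\]
The supports of $d\chi$ and of $F^*\chi-\chi$ are s-sets, because $F$ preserves each component of $\partial\setminus\cR$ in forward time and $\chi$ is constant near it.

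Since $D$ is contractible, we can write $F^*\omega(\eta)-\omega(A\eta)=d\lambda(\eta)$ on $p^{-1}(D)$, with $\lambda$ linear in $\eta$. The form
\[
\kappa_D(\eta)=(F^*\chi-\chi)\,F^*\omega(\eta)-d\chi\wedge\lambda(\eta)
\]
is supported in a fixed s-set, and $d\kappa_D(\eta)=F^*\alpha_D(\eta)-\alpha_D(A\eta)$. Therefore
\begin{equation}\label{eq:telescope}
F^{n*}\alpha_D(A^{-n}\eta)=\alpha_D(\eta)+d\sum_{k=0}^{n-1}F^{k*}\kappa_D(A^{-k-1}\eta).
\end{equation}
Let $\eta\in V_+^{u-1}$. Then the summands have degree $u-1$, and by (\ref{eq:estimate}) the series converges in $L^1_{\rm loc}$. Its sum $K_D(\eta)$ is supported in an s-set. We obtain a closed current of degree $u$,
\[
S_D(\eta)=\lim_{n\to\infty}F^{n*}\alpha_D(A^{-n}\eta)=\alpha_D(\eta)+dK_D(\eta).
\]

\subsection{Positivity of intersections}\label{ss:positivity}

Let $g$ be a lift of $f$ which is a saddle. We call $x\in\wM$ {\em heavy} for $g$ if there is an s-set $Z$ of $g$ such that every neighborhood $O$ of $x$ satisfies
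\[
\liminf_{n\to\infty}\frac1n\log\int_{O\cap g^{-n}Z}J_n\geq\log\rho.
\]
Let $H^+(g)$ be the set of heavy points. Replacing $f$ and $g$ by their inverses, we define $H^-(g)$; the corresponding Jacobian along $E^s$ is denoted by $J_n'$. For every lift $h$ of a power of $f$ we have $H^\pm(hgh^{-1})=hH^\pm(g)$, since $h$ changes the integrals by bounded factors.

\begin{lem}\label{l:heavy}
If $D$ is admissible for a saddle $g$ and $\eta\in V_+^{u-1}$, then $\supp S_D(\eta)\subset H^+(g)$.
\end{lem}
\begin{proof}
Let $O$ be a bounded neighborhood of a point of the support, and choose a test form in $O$ on which $S_D(\eta)$ does not vanish. Put $Z=\supp d\chi$. By (\ref{eq:point}) and Lemma \ref{l:trap}, the pairing of the test form with $g^{n*}\alpha_D(A^{-n}\eta)$ is $\lesssim\rho^{-n}\int_{O\cap g^{-n}Z}J_n$. This pairing has a non-zero limit.
\end{proof}

The next proposition is the main step. Roughly speaking, it says that heavy stable and unstable sets intersect only with positive sign. So they cannot meet at all when their algebraic intersection vanishes.

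\begin{prop}\label{p:positive}
There is $\delta>0$ with the following property. Let $g,g'$ be lifts of $f$ which are saddles. Suppose that the repelling pair of $g$ and the attracting pair of $g'$ are disjoint and unlinked in $\partial\HH^2$. Then $d(H^+(g),H^-(g'))\geq\delta$.
\end{prop}
\begin{proof}
We first construct a smoothing operator. Choose vector fields $X_1,\dots,X_m$ that span every tangent space of $M$. For $v\in\R^m$, let $e_v$ be the time-one map of $\sum v_iX_i$, lifted to $\wM$. Fix a small ball around $0\in\R^m$ on which $v\mapsto e_v(z)$ is a submersion for every $z$, and on which
\begin{equation}\label{eq:cone}
e_v^*\omega^u\wedge\omega^s\geq\tfrac12\,\omega^u\wedge\omega^s.
\end{equation}
Let $\sigma\geq0$ be a smooth bump function supported in this ball, with $\sigma(0)>0$, and put
\[
\Pi\alpha=\int\sigma(v)\,e_v^*\alpha\,dv.
\]
The image of the measure $\sigma\,dv$ under $v\mapsto e_v(z)$ has a bounded density. By compactness of $M$, there is $\delta>0$ such that this density has a uniform positive lower bound on the $2\delta$-ball around $z$. The operator $\Pi$ commutes with $d$, moves supports by a bounded amount, and is locally bounded from $L^1$ to $C^0$.

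Suppose that $x\in H^+(g)$ and $y\in H^-(g')$ satisfy $d(x,y)<\delta$. Let $Z$ and $Z'$ be the s-set of $g$ and the u-set of $g'$ given by the definition. Choose smooth functions $\psi,\psi'\colon\wM\longrightarrow[0,1]$ that equal one on $Z,Z'$ and are supported in their $1$-neighborhoods. Choose a smooth $u$-form $\nu$ and a smooth $s$-form $\nu'$ on $M$ that are positive on $E^u$ and $E^s$ respectively. Put
\[
a_n=g^{n*}(\psi\nu),\qquad b_n=(g'^{-n})^*(\psi'\nu'),\qquad I_n=\int\Pi a_n\wedge b_n.
\]
By Lemma \ref{l:trap}, all $\Pi a_n$ are supported in one s-set $Z_1$ of $g$, and all $b_n$ in one u-set $Z_2$ of $g'$. The two pairs of points are disjoint, so $Z_1\cap Z_2$ is compact and $I_n$ is defined.

\medskip
\noindent{\em Lower bound.} By (\ref{eq:point}),
\[
a_n=(\psi\circ g^n)J_n\,\big(c_n\omega^u+O(\theta^n)\big),\qquad
b_n=(\psi'\circ g'^{-n})J'_n\,\big(c'_n\omega^s+O(\theta^n)\big),
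\]
where the functions $c_n,c_n'$ lie between two positive constants. By (\ref{eq:cone}), for large $n$ the form $e_v^*a_n\wedge b_n$ is at every point $z$ at least a fixed positive multiple of
\[
\big((\psi\circ g^n)J_n\big)(e_vz)\cdot\big((\psi'\circ g'^{-n})J_n'\big)(z)\;\omega^u\wedge\omega^s.
\]
Let $O,O'$ be the $\delta/2$-balls around $x,y$. Integrating over $v$ and $z$, we obtain
\[
I_n\geq c\int_{O\cap g^{-n}Z}J_n\cdot\int_{O'\cap g'^{n}Z'}J_n'
\]
for some $c>0$. Hence $\liminf\frac1n\log I_n\geq2\log\rho$.

\medskip
\noindent{\em Upper bound.} The two pairs are unlinked, so some geodesic separates them. Outside a compact set, $p(Z_1)$ and $p(Z_2)$ lie on opposite sides of it. Each of the two sets can be pushed into its own open half-plane by a compactly supported flow transverse to the geodesic. Combining these flows, we obtain a compactly supported isotopy $k_t$ of $\wM\cong\HH^2\times Y$, starting at the identity, with $k_1(Z_2)\cap Z_1=\emptyset$. Thus $k_1^*\Pi a_n\wedge b_n=0$.

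Cartan's formula gives $\mathrm{id}-k_1^*=dP+Pd$, where the operator $P$ is $C^0$-bounded and involves only a fixed compact set. By Stokes' theorem, there is a compact set $Q$ such that
\[
|I_n|\leq C\big(\|a_n\|_{L^1(Q)}\|db_n\|_{L^1(Q)}+\|da_n\|_{L^1(Q)}\|b_n\|_{L^1(Q)}\big).
\]
The forms $da_n$ and $db_n$ have degrees $u+1$ and $s+1$. So (\ref{eq:estimate}), applied to $g$ and to $g'^{-1}$, gives $|I_n|\lesssim\theta^n\rho^{2n}$. This contradicts the lower bound.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:surface}}

Let $(\Lambda,\Phi)$ be as in Proposition \ref{p:NT} (2), and let $\pi\colon\wM\longrightarrow M_\Lambda$ be the covering map. Denote the attracting points by $a_i$ and the repelling points by $r_j$, and fix the arcs $\cR$ and $\cA$.

For each $a_i$ let $g_i$ be the saddle given by the proposition. After conjugating it by a large negative power of $F$, we may assume that its repelling points project into $\cR$. The geodesic between these points bounds a half-plane $\widetilde D_i$ which is admissible for $g_i$ and contains the lift of $a_i$ in its ideal arc. It projects injectively onto a half-plane $D_i\subset\Sigma_\Lambda$ which is admissible for $F$. Symmetrically, each $r_j$ gives a saddle $g_j'$ and a half-plane $D_j'$ which is admissible for $F^{-1}$. After passing to powers, we may assume that $F$ and all $g_i,g_j'$ are lifts of $f$ itself.

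For $\eta\in V_+^{u-1}$, let $S_i(\eta)=S_{D_i}(\eta)$ be the current on $M_\Lambda$ defined by $F$. For $\eta'\in V_-^{s-1}$, let $U_j(\eta')$ be the current defined in the same way by $F^{-1}$ and $D_j'$. We prove three statements about these currents.

\medskip
\noindent{\em Step 1: $\sum_iS_i(\eta)=0$ and $\sum_jU_j(\eta')=0$.}

Let $\chi_i$ be the function associated with $D_i$. The support of $\chi_0=1-\sum_i\chi_i$ is an s-set, and
\[
\sum_iF^{n*}\alpha_{D_i}(A^{-n}\eta)=-d\,F^{n*}\big(\chi_0\,\omega(A^{-n}\eta)\big).
\]
The form in parentheses has degree $u-1$, so its pullback tends to zero in $L^1_{\rm loc}$ by (\ref{eq:estimate}). The second identity is symmetric.

\medskip
\noindent{\em Step 2: If $\supp S_i(\eta)$ meets $\supp U_j(\eta')$, then $a_i$ and $r_j$ are adjacent in $\partial$.}

Apply the construction of Section \ref{ss:currents} to $g_i$ and $\widetilde D_i$, using the lift of $\chi_i$ and the forms $\pi^*\omega(\eta)$. We obtain currents $T(\eta)$ on $\wM$, supported in $H^+(g_i)$ by Lemma \ref{l:heavy}. Write $\kappa=\kappa_{\widetilde D_i}$. All forms $g_i^{m*}\kappa(\eta)$ are supported in one s-set $Z$ of $g_i$. The repelling points of $g_i$ lie in the domain of discontinuity of $\Lambda$ and project into $\cR$. Hence $\pi$ is proper on $Z$, and $\pi(Z)$ is an s-set of $F$. Pushing forward, we get
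\begin{equation}\label{eq:compare}
F^{n*}\pi_*T(A^{-n}\eta)=F^{n*}\alpha_{D_i}(A^{-n}\eta)+d\sum_{m\geq0}F^{n*}\pi_*g_i^{m*}\kappa(A^{-n-m-1}\eta).
\end{equation}

Let $Q\subset M_\Lambda$ be compact, and suppose that the $m$-th summand does not vanish at $x\in Q$. By Lemma \ref{l:trap}, the points $x,\dots,F^nx$ lie in a fixed compact set. The lifts of $F^nx$ that contribute lie in a fixed compact subset of $Z$, so their number is bounded. By Lemma \ref{l:trap} again, their first $m$ iterates under $g_i$ lie in a fixed compact set.

If $X$ is $n$-small and $X'$ is $m$-small, then $X\cap f^{-n}X'$ is $(n+m)$-small. So Lemmas \ref{l:growth} and \ref{l:attract}, applied to $F$ and to $g_i$, show that $J_{n+m}$ has integral $\lesssim\rho^{n+m}$ over the set of such points $x$. The summand has degree $u-1$, so by (\ref{eq:point}) its norm in $L^1(Q)$ is $\lesssim\theta^{n+m}$. Thus the series in (\ref{eq:compare}) tends to zero as $n\to\infty$, and
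\[
S_i(\eta)=\lim_{n\to\infty}F^{n*}\pi_*T(A^{-n}\eta).
\]
It follows that $\supp S_i(\eta)$ lies in the closure of $\bigcup_nF^{-n}\pi(H^+(g_i))$. Symmetrically, $\supp U_j(\eta')$ lies in the closure of $\bigcup_nF^{n}\pi(H^-(g_j'))$.

If the two supports meet, we can therefore find conjugates $g$ of $g_i$ and $g'$ of $g_j'$, by elements of the group generated by $\Lambda$ and $F$, with $d(H^+(g),H^-(g'))<\delta$. The repelling pair of $g$ lies in one lift of the basin of $a_i$. The attracting pair of $g'$ lies in one lift of the basin of $r_j$. By Proposition \ref{p:positive}, these two arcs cannot be disjoint. Hence the basins meet, which means that $a_i$ and $r_j$ are adjacent.

\medskip
\noindent{\em Step 3: There are $\eta,\eta',i,j$ such that $\supp S_i(\eta)$ meets $\supp U_j(\eta')$.}

Let $a_i$ and $r_j$ be adjacent. The boundaries of $D_i$ and $D_j'$ cross exactly once. Choose homogeneous classes $\eta\in V_+$ and $\eta'\in V_-$ with $\int_Y\eta\cup\eta'=1$. Integration along the fiber gives
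\begin{equation}\label{eq:pairing}
\int\alpha_{D_i}(\eta)\wedge\alpha_{D_j'}(\eta')=\pm1.
\end{equation}
By (\ref{eq:telescope}), the integral is unchanged if we replace $\alpha_{D_i}(\eta)$ by $F^{n*}\alpha_{D_i}(A^{-n}\eta)$. The integrands stay in a fixed compact set, so by (\ref{eq:estimate}) the integral would tend to zero if $\deg\eta+1\neq u$. Hence $\deg\eta=u-1$ and $\deg\eta'=s-1$, and the currents $S_i(\eta)$ and $U_j(\eta')$ are defined.

There is an s-set $Z^+$ such that $S_i(\eta)$ and $\alpha_{D_i}(\eta)$ define the same class in cohomology with support in $Z^+$. Likewise, $U_j(\eta')$ and $\alpha_{D_j'}(\eta')$ define the same class with support in a u-set $Z^-$. The cup product of these classes has support in the compact set $Z^+\cap Z^-$, and it is non-zero by (\ref{eq:pairing}). It would vanish if the two currents had disjoint supports. This proves Step 3.

\medskip
Now let $x\in\supp S_i(\eta)\cap\supp U_j(\eta')$. By Step 1, $x$ also lies in $\supp S_{i'}(\eta)$ for some $i'\neq i$ and in $\supp U_{j'}(\eta')$ for some $j'\neq j$. By Step 2, each of $a_i,a_{i'}$ is adjacent to each of $r_j,r_{j'}$. So these four points are all the fixed points on one circle of $\partial$. But every circle has at least six fixed points. This contradiction completes the proof of Theorem \ref{t:surface}.\qed

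\section{Geometric manifolds and products}\label{s:end}

We now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{t:main}]
Pass to a finite cover with an oriented Anosov diffeomorphism and apply Proposition \ref{p:structure}. Cases (2) and (3) are excluded by Theorems \ref{t:identity} and \ref{t:surface}. Hence $\pi_1(M)$ is virtually nilpotent by Proposition \ref{p:polycyclic}. Since it is also torsion-free, $M$ is homotopy equivalent to an infranilmanifold. It is homeomorphic to that manifold by~\cite{FH} if $\dim M\geq5$ and by~\cite[Section 11.5]{FQ} if $\dim M=4$. In lower dimensions, $M$ is a torus by~\cite{Franks,Newhouse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:products}]
Every finite cover of $B\times N$ is covered by a product of finite covers of the factors. So we may assume that there is an oriented Anosov diffeomorphism $f$ of $B\times N$. In the locally symmetric case we may also assume that $B$ is irreducible, by moving the other factors into $N$. By Lemma \ref{l:factor}, a power of $f$ satisfies $p\circ f\simeq\varphi\circ p$ for a self-homotopy equivalence $\varphi$ of $B$.

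If $B$ is a surface, then $\varphi$ is homotopic to a homeomorphism, contradicting Theorem \ref{t:surface}. If $\dim B\geq3$, then $\Out(\pi_1(B))$ is finite. In the locally symmetric case this is Mostow rigidity. In the hyperbolic case it follows from~\cite{BF}, because $\pi_1(B)$ does not split over a trivial or cyclic subgroup. A further power of $f$ now contradicts Theorem \ref{t:identity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:four}]
We refer to~\cite{Hillman} for the four-dimensional geometries. If $M$ is aspherical, then $\pi_1(M)$ is virtually nilpotent by Theorem \ref{t:main}. So the geometry is $\R^4$, $Nil^3\times\R$ or $Nil^4$. In the last two cases, $M$ is finitely covered by a nilmanifold whose fundamental group has an infinite cyclic last term in its lower central series. No automorphism of such a group is hyperbolic, which contradicts Manning's theorem~\cite{Manning}.

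If $M$ is not aspherical, then it has a finite cover with an oriented Anosov diffeomorphism $f$ which is $S^4$, $\mathbb{CP}^2$, $S^3\times S^1$ or an $S^2$-bundle over an oriented surface. By~\cite{Franks,Newhouse} we have $u=s=2$. The second Betti number is at most two, so the intersection form has a finite automorphism group. Thus the spectral radius of $f^*$ on $H^2$ does not exceed that on $H^0$, contradicting Proposition \ref{p:gap}.
\end{proof}

\end{document}
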